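\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[A measured Nielsen--Thurston theorem]{A measured Nielsen--Thurston
theorem\\ for surfaces of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Thurston's construction of invariant measured laminations to
surfaces of arbitrary topological type. We show that a mapping class whose
intersection numbers grow at most exponentially is tempered, twists along a
lamination, or returns to an open subsurface as an affine pseudo-Anosov map of
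a half-translation structure. A series of intersection numbers decides whether
this map is ergodic and whether the area is finite. This yields a topological
characterization of the mapping classes that stretch a binding pair of
measured laminations with finite intersection number.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected orientable surface. When $S$ has finite type, an
irreducible mapping class of infinite order preserves two transverse geodesic
laminations. Thurston's theorem \cite{Th} says much more: the laminations
carry transverse measures, which are scaled by $\lambda^{\pm1}$, and the
mapping class is affine in the resulting flat structure. The number $\lambda$
is the growth rate of intersection numbers of curves.

Bestvina, Fanoni and Tao \cite{BFT} began a Nielsen--Thurston theory in
infinite type. They call $f$ \emph{tempered} if $i(f^n\alpha,\beta)$ is
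bounded in $n$ for all curves $\alpha,\beta$, and they classify the
well-tempered maps. For the other mapping classes they propose to look for
invariant laminations. They also explain why the classical routes to
transverse measures are blocked: there is no suitable Teichm\"uller space, and
transition matrices are infinite. In this paper we construct the measures and
the flat structure.

We need a few definitions. Say that $f$ has \emph{finite growth} if
$\limsup i(f^n\alpha,\beta)^{1/n}<\infty$ for all curves $\alpha,\beta$. For
example, this holds if $f$ is the restriction of a diffeomorphism of a closed
surface to an invariant open set, since lengths then grow at most
exponentially. Say that $f$ is \emph{irreducible} if, for every curve
$\alpha$, every complete simple geodesic crosses some iterate of $\alpha$.

Following \cite{BFT}, we call a limit of iterates of a curve \emph{robust} if
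unboundedly many strands of a single iterate come close to it. A mapping class
is \emph{twisting} if it preserves a geodesic lamination containing both a
robust limit of forward iterates and a robust limit of backward iterates. The
model is a Dehn twist. Finally, a \emph{horseshoe} is a pair of lifts of a
power of $f$ that act on four intervals of the circle at infinity like the two
branches of Smale's horseshoe (Section~\ref{sec:robust}). It spans a connected
$\pi_1$-injective open subsurface $U\subset S$ to which $f$ returns
(Section~\ref{sec:span}).

\begin{thmintro}\label{A}
Let $f$ be a mapping class of finite growth. Then at least one of the
following holds.
\begin{enumerate}
\item $f$ is tempered.
\item $f$ is twisting.
\item $f$ has a horseshoe, and its first return to the spanned subsurface $U$
is an affine pseudo-Anosov map of a half-translation structure on $U$.
\end{enumerate}
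If $f$ is irreducible, then exactly one of these holds, and in the third case
$U=S$.
\end{thmintro}

The main step applies to every horseshoe of every mapping class. It shows that
growth is the only obstruction.

\begin{thmintro}\label{B}
Let $U$ be spanned by a horseshoe of a mapping class $f$, and let $g$ be the
first return. Let $\lambda$ be the supremum of
$\limsup i(g^n\beta,\beta')^{1/n}$ over closed curves $\beta,\beta'$ in $U$.
Then $\lambda>1$, and $g$ is an affine pseudo-Anosov map of some
half-translation structure on $U$ if and only if $\lambda<\infty$. In that
case there are measured laminations $\mu^\pm$ binding $U$ with
$g\mu^\pm=\lambda^{\pm1}\mu^\pm$, and $\lambda$ is the least stretch factor of
an affine representative.
\end{thmintro}

Here two laminations \emph{bind} if every geodesic meeting $U$ crosses a leaf
of one of them. The area of the flat structure is $i(\mu^+,\mu^-)$. It need
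not be finite, and affine maps of infinite area need not be recurrent
\cite{Ho}. Both properties can be read off from intersection numbers. The
subsurface $U$ is filled by the orbit of a pair $\alpha$ of closed geodesics,
chosen in Section~\ref{sec:span}. Put
\[\Sigma_N=\sum_{n=0}^N\lambda^{-n}\,i(g^n\alpha,\alpha).\]

\begin{thmintro}\label{C}
In Theorem~\ref{B}, suppose that $\lambda<\infty$, and let $A$ be the affine
map defined by $\mu^\pm$.
\begin{enumerate}
\item If $\Sigma_N$ is bounded, almost every orbit of $A$ leaves every compact
set.
\item If $\Sigma_N\to\infty$, then $A$ is conservative and ergodic. Up to
scale, $\mu^\pm$ are then the only measured laminations on $U$ with
eigenvalues $\lambda^{\pm1}$.
\item The area is finite if and only if $\limsup\Sigma_N/N>0$.
\end{enumerate}
\end{thmintro}

There is a converse, which identifies the mapping classes that are
pseudo-Anosov in Thurston's original sense.

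\begin{thmintro}\label{D}
For a mapping class $f$ of $S$ the following are equivalent.
\begin{enumerate}
\item There are measured laminations $\mu^\pm$ binding $S$, and $t>1$, such
that $f\mu^\pm=t^{\pm1}\mu^\pm$ and $i(\mu^+,\mu^-)<\infty$.
\item $f$ has a horseshoe spanning $S$, with $\lambda<\infty$ and
$\limsup\Sigma_N/N>0$.
\end{enumerate}
In this case $t=\lambda$, the $\mu^\pm$ are unique up to scale, and the
centralizer of $f$ is realized by a group of affine homeomorphisms.
\end{thmintro}

These results do not complete the program of \cite{BFT}. We do not analyze
tempered or twisting maps further, and we do not claim that the subsurfaces
spanned by different horseshoes are disjoint.

\subsection*{Strategy of proof}
If $f$ is not tempered, many parallel strands of $f^n\alpha$ cross some curve.
They produce a robust forward limit together with a robust backward limit. If
the orbits of these two geodesics cross, we get a horseshoe. Otherwise $f$ is
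twisting.

In place of Perron--Frobenius theory we use Patterson's construction
\cite{Pa}, applied to the currents $\sum s^{-n}g^n\alpha$. The limit is
locally finite in $U$ because the orbit of $\alpha$ fills. It is a lamination
because its intersection number with $g^n\alpha$ tends to zero. The real
difficulty is to show that $\mu^+$ and $\mu^-$ cross at all, since the
intersections of $g^n\alpha$ with $g^{-n}\alpha$ may all escape to infinity.
This is where the horseshoe is needed: if $\mu^+$ avoided it, the leaves of
$\mu^+$ would have an invariant coorientation, which is impossible
(Lemma~\ref{lem:coorient}).

\subsection*{Connection to earlier work}
Invariant laminations for end-periodic maps are due to Handel and Miller; see
\cite{CCF}. Flat models have been built from finite Markov data by Bonatti,
Langevin and Jeandenans \cite{BL} and by de Carvalho \cite{dC}, and from
infinite multicurves by the Hooper--Thurston--Veech construction \cite{MV}.
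Sagman and \v Sari\'c \cite{SS} realize pairs of foliations by quadratic
differentials. They apply this to big mapping classes that are \emph{assumed}
to stretch a filling pair of finite Dirichlet integral. Our concern is to
produce such a pair from the mapping class. The passage from a pair to a flat
surface is the classical one of \cite{CB,Th}; compare \cite{Gu}.
Theorem~\ref{C} is modeled on the Hopf--Tsuji--Sullivan dichotomy \cite{Su}
and on Vere-Jones' theory of infinite matrices \cite{VJ}. Degenerating circle
maps as in Section~\ref{sec:robust} also appear in Kova\v cevi\'c's work
\cite{Ko}.

\section{Background}

\subsection*{Standing assumptions}
We write $S=\HH/\Gamma$ with $\Gamma$ of the first kind, and we exclude the
thrice-punctured sphere. \emph{Curves} are simple and essential, while
\emph{closed curves} may intersect themselves. Every geodesic crosses some
curve. Periodic classes are tempered, so we assume that $f$ has infinite
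order.

Lifts of homeomorphisms extend to the circle at infinity
\cite[Theorem~3.1]{BFT}. Let $\Gamma_f$ be the group of all lifts of all
powers of $f$, acting on the circle and hence on geodesics. A lift of $f^n$
has \emph{degree} $n$, and $\Gamma$ is the subgroup of degree zero. For closed
geodesics, $i(\alpha,\beta)$ is the number of $\Gamma$-orbits of crossing
pairs of lifts. It is at most the number of intersections of any transverse
representatives. The letter $C$ denotes positive constants that do not depend
on the iterate.

\subsection{Crossing components}
A family of geodesics in $\HH$ splits into \emph{components}, the classes of
the equivalence relation generated by crossing. If a component $\N$ has at
least two members, its \emph{open hull} $\Omega_\N$ is the interior of the
convex hull of its union. It contains every member of $\N$.

\begin{lemma}\label{lem:hull}
Every geodesic meeting $\Omega_\N$ crosses a member of $\N$. Distinct
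components have disjoint open hulls.
\end{lemma}

\begin{proof}
A geodesic meeting $\Omega_\N$ has endpoints of members strictly on both
sides. If it crossed no member, it would disconnect $\N$.

If two open hulls meet, we can choose three endpoints from each component so
that the two ideal triangles overlap. Either two of their sides cross, or the
triangles coincide. In both cases, two tripods with these ends, drawn in the
unions of the two components, must meet.
\end{proof}

\subsection{Measured laminations and flat structures}
Let $\Omega$ be an open hull or all of $\HH$, and let $H\le\Gamma$ preserve
it. A \emph{current} on $U=\Omega/H$ is an $H$-invariant measure on the
geodesics contained in $\Omega$ that is finite on those meeting any given
compact subset of $\Omega$. The geodesics in its support are its
\emph{leaves}. A nonzero current with no crossing leaves is a \emph{measured
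lamination}. For a closed geodesic $\beta$, the number $i(\nu,\beta)$ is the
$\nu$-measure of the geodesics crossing a lift of $\beta$, modulo the
stabilizer of that lift. Maps act on currents by pushforward.

Two measured laminations \emph{bind} if every geodesic meeting $\Omega$
crosses a leaf of one of them. They then have no common leaf, and their leaves
form a single component. Indeed, by Lemma~\ref{lem:hull} a boundary geodesic
of the open hull of a component crosses no leaf, so this hull is $\Omega$.

A \emph{half-translation structure} is an atlas with transition maps
$z\mapsto\pm z+c$, away from a closed discrete set of cone points of angles
$k\pi$ with $k\ge3$. It need not be complete. We write $m$ for its area. An
\emph{affine pseudo-Anosov map} with stretch factor $t>1$ is a homeomorphism
with derivative $\pm\operatorname{diag}(t,t^{-1})$ in the charts.

\section{Robust limits and horseshoes}\label{sec:robust}

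A geodesic $a\subset\HH$ is a \emph{robust forward limit} if there is a curve
$\delta$ such that, in every neighborhood of $a$ in the space of geodesics,
the number of lifts of $f^n\delta$ is unbounded for $n\ge0$. Robust backward
limits are defined using $n\le0$.

\begin{lemma}\label{lem:robust}
If $a$ is a robust limit, no two geodesics of $\Gamma_fa$ cross.
\end{lemma}

\begin{proof}
Suppose that $a$ crosses $\Phi a$, where $\Phi$ has degree $j$. Choose a
neighborhood $B$ of $a$ such that every geodesic of $B$ crosses every geodesic
of $\Phi B$ in a small disk that embeds in $S$. If $B$ contains $x$ lifts of
$f^n\delta$, then
$x^2\le i(f^n\delta,f^{n+j}\delta)=i(\delta,f^j\delta)$. So $x$ is bounded, a
contradiction.
\end{proof}

Let $J_1^+,J_1^-,J_2^+,J_2^-$ be disjoint nondegenerate closed intervals of
the circle, in this cyclic order. Let $I_i^\pm$ be the component of the
complement of $J_1^\mp\cup J_2^\mp$ that contains $J_i^\pm$. An element
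$F\in\Gamma_f$ of positive degree is \emph{Markov} if
\[F\big(\overline{I_i^+}\big)\subset\interior J_i^+\qquad(i=1,2).\]
It follows that $F^{-1}\big(\overline{I_i^-}\big)\subset\interior J_i^-$. A
\emph{horseshoe} consists of four such intervals and two Markov elements
$F_1,F_2$ of the same degree, such that $F_1\big(\overline{I_i^+}\big)$ and
$F_2\big(\overline{I_i^+}\big)$ are disjoint for $i=1,2$.

\begin{prop}\label{prop:tri}
Every mapping class is tempered, is twisting, or has a horseshoe.
\end{prop}

\begin{proof}
Suppose that $f$ is not tempered. Then $M=i(f^n\alpha,\beta)$ tends to
infinity along some sequence $n\to+\infty$, for some curves $\alpha,\beta$
\cite[Lemma~4.1]{BFT}. We pass to subsequences freely. Fix lifts
$\tilde\alpha,\tilde\beta$, a half-open fundamental segment in each, and an
orientation of $\tilde\beta$.

The $M$ lifts of $f^n\alpha$ crossing the segment of $\tilde\beta$ are
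disjoint. So they are linearly ordered, and their left and right endpoints
vary monotonically. Divide them into about $\sqrt M$ runs of about $\sqrt M$
consecutive lifts. In some run, the left endpoints and the right endpoints
each span an arc of length $O(1/\sqrt M)$. We may assume that these runs
converge to a geodesic $a$, the left endpoints tending to $a_1$ and the right
ones to $a_2$. Then $a$ is a robust forward limit.

For each $c$ in the middle third of the run, choose $\Phi_c$ of degree $n$
such that $\Phi_c\tilde\alpha=c$ and $r_c=\Phi_c^{-1}\tilde\beta$ crosses the
segment of $\tilde\alpha$. The $r_c$ are distinct lifts of $f^{-n}\beta$,
because no element of $\Gamma$ preserving $\tilde\beta$ sends one $c$ to
another. By compactness, we can keep a number of $c$'s tending to infinity for
which $r_c$ converges to an oriented geodesic $r$. Then $r$ is a robust
backward limit.

Choose two of these, $c$ and $c'$, more than $2k$ steps apart, where
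$k\to\infty$. Let $c_-,c_+$ be the lifts $k$ steps before and after $c$.
Distinct lifts of $\alpha$ are a definite distance apart, so the distance from
$\Phi_c^{-1}c_\pm$ to $\tilde\alpha$ tends to infinity. These two geodesics
cross $r_c$ on opposite sides of $\tilde\alpha$, so they shrink to the two
endpoints of $r$. The two arcs between them therefore exhaust the left and the
right arc of $r$. The map $\Phi_c$ sends these arcs to the two arcs between
$c_-$ and $c_+$, which shrink to $a_1$ and $a_2$. The same holds for
$\Phi_{c'}$, with image arcs disjoint from those of $\Phi_c$.

If no geodesic of $\Gamma_fa$ crosses $r$, then by Lemma~\ref{lem:robust} the
closure of $\Gamma_fa\cup\Gamma_fr$ is an invariant lamination, and $f$ is
twisting.

Otherwise, let $\Psi a$ cross $r$. Take small intervals $J_i^+$ around the
endpoints of $\Psi a$, and $J_i^-$ around those of $r$. For large $n$, the
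maps $\Phi=\Psi\Phi_c$ and $\Phi'=\Psi\Phi_{c'}$ send the two intervals
$\overline{I_i^+}$ into the interiors of the two $J_i^+$. They induce the same
permutation of the indices and have disjoint images. So $\Phi\Phi$ and
$\Phi'\Phi$ form a horseshoe.
\end{proof}

\section{The subsurface spanned by a horseshoe}\label{sec:span}

Fix a horseshoe. Let $B^\pm$ be the set of geodesics joining $J_1^\pm$ to
$J_2^\pm$, and let $E^\pm\supset B^\pm$ be the open set of geodesics joining
$I_1^\pm$ to $I_2^\pm$. Then $F_j^{\pm1}E^\pm\subset B^\pm$, and every
geodesic of $B^+$ crosses every geodesic of $B^-$. Put
$G=\langle F_1,F_2\rangle$ and $H_0=G\cap\Gamma$.

\begin{lemma}
There are axes $\eta^\pm$ of hyperbolic elements of $H_0$ that join
$\interior J_1^\pm$ to $\interior J_2^\pm$.
\end{lemma}

\begin{proof}
The group $H_0$ is normal in $G$ and contains $\gamma=F_2F_1^{-1}\ne1$. So its
limit set $L$ is nonempty and $G$-invariant. Suppose that $L$ misses one of
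the four intervals $I_i^\pm$. Then $G$ preserves the complementary interval of
$L$ containing it. Hence $H_0$ fixes a point and is cyclic, and $F_1$
conjugates $\gamma$ to $\gamma^{\pm1}$. Writing $I=I_1^+$, we get
$F_2I=F_1\gamma^{\pm1}I$. Since $F_1I$ and $F_2I$ are disjoint, so are $I$ and
$\gamma I$. But $F_2I=\gamma F_1I$ lies in both.

So $L$ meets each $I_i^\pm$, and by invariance it meets each
$\interior J_i^\pm$. In particular $H_0$ is nonelementary, and the endpoint
pairs of its axes are dense in $L\times L$.
\end{proof}

Note that the geodesics of $E^\pm$ cross $\eta^\mp$ within a compact segment.

Let $\N$ be the component of the family $\Gamma_f\{\eta^+,\eta^-\}$ that
contains $\eta^+$ and $\eta^-$, and let $\Omega=\Omega_\N$. Since $F_j\eta^+$
crosses $\eta^-$, the stabilizer of $\N$ in $\Gamma_f$ contains $G$. Write
this stabilizer as $\langle H,F\rangle$, where $H$ is the stabilizer in
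$\Gamma$ and $F$ has least positive degree $d$. By Lemma~\ref{lem:hull},
\[U=\Omega/H\]
is an open subsurface of $S$. We say that it is \emph{spanned} by the
horseshoe, and we call $g=f^d$ the \emph{first return}. We say that $g$ is
affine pseudo-Anosov on $U$ if there is an affine pseudo-Anosov map
$A\colon U\to U$ homotopic in $S$ to $g|_U$. If $U=S$, then $d=1$ and $A$ is
isotopic to $f$ \cite{Ep}.

Let $\alpha$ be the projection of $\eta^+\cup\eta^-$. The set of lifts of
$g^n\alpha$ to $\Omega$ is $\alpha_n=F^nH\{\eta^+,\eta^-\}$, which we also
view as a current. We have $\N=\bigcup_{n\in\Z}\alpha_n$. Put
$a_n=i(g^n\alpha,\alpha)=a_{-n}$.

\begin{lemma}\label{lem:harnack}
For each compact $K\subset\Omega$ there are $C$ and $q$ such that every
current $\nu$ satisfies
\[\nu\{\ell:\ell\cap K\ne\emptyset\}\le C\sum_{|j|\le q}i(\nu,g^j\alpha).\]
Consequently $\lambda=\limsup a_n^{1/n}$. Moreover, $\lambda>1$.
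\end{lemma}

\begin{proof}
The geodesics meeting $K$ form a compact set, and each crosses a member of
$\N$. So there are finitely many compact segments of members of $\N$ such that
each of these geodesics crosses one of them. This proves the inequality.
Applying it twice gives $i(g^n\beta,\beta')\le C\sum_{|j|\le q'}a_{n+j}$ for
closed geodesics $\beta,\beta'$ in $U$. Peripheral curves of $U$ contribute
nothing, so $\lambda=\limsup a_n^{1/n}$.

Let $kd$ be the degree of $F_1$. The $2^n$ positive words of length $n$ in
$F_1,F_2$ send $\eta^+$ to distinct geodesics of $\alpha_{kn}\cap B^+$. Hence
$2^n\le Ca_{kn}$ and $\lambda\ge2^{1/k}$.
\end{proof}

The next lemma forces invariant objects to run through the horseshoe.

\begin{lemma}\label{lem:coorient}
Let $\mathcal L$ be a $G$-invariant set of geodesics, one of which crosses
$\eta^+$ or $\eta^-$. Then $\mathcal L$ meets both $B^+\cup E^-$ and
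$B^-\cup E^+$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal L$ misses $B^+\cup E^-$, and let $\ell\in\mathcal L$.
Since $\ell\notin B^+$, one of the intervals $J_i^+$ contains no endpoint of
$\ell$. Since $\ell\notin E^-$, it does not separate $J_1^+$ from $J_2^+$. So
exactly one of the two open arcs bounded by $\ell$ contains one of the
$J_i^+$. Call this arc $c(\ell)$.

As $F_j^{-1}J_i^+\supset J_i^+$, we have $c(F_j^{-1}\ell)=F_j^{-1}c(\ell)$.
Hence $c$ is $G$-equivariant. Now take $\ell\in\mathcal L$ crossing the axis
of a hyperbolic element $h\in H_0$. The arcs $c(h^n\ell)=h^nc(\ell)$ shrink to
a point as $n\to+\infty$ or as $n\to-\infty$. This is absurd, since each
contains $J_1^+$ or $J_2^+$. The second assertion is symmetric.
\end{proof}

\section{Invariant measured laminations}\label{sec:measure}

\begin{lemma}\label{lem:box}
Let $\nu$ be a nonzero current with $F\nu=t^{\pm1}\nu$, where $t>1$. Then
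$\nu(B^\pm)>0$.
\end{lemma}

\begin{proof}
We treat the sign $+$. The set $E^-$ has finite measure, and it contains
$F_1^{-1}E^-$, which has measure $t^k\nu(E^-)$. So $\nu(E^-)=0$. By
Lemma~\ref{lem:harnack} and the eigenvalue equation, $i(\nu,\alpha)>0$. If
$\nu(B^+)=0$, the complement of the null set $G(B^+\cup E^-)$ contradicts
Lemma~\ref{lem:coorient}.
\end{proof}

\begin{prop}\label{prop:measure}
If $\lambda<\infty$, there are measured laminations $\mu^\pm$ binding $U$ with
$F\mu^\pm=\lambda^{\pm1}\mu^\pm$. No leaf of a current with eigenvalue
$\lambda^{\pm1}$ crosses a leaf of $\mu^\pm$.
\end{prop}

\begin{proof}
The series $\sum_{n\ge0}a_ns^{-n}$ converges for $s>\lambda$ and diverges for
$s<\lambda$. As in \cite{Pa}, choose a nondecreasing sequence $b_n\ge1$ with
$b_{n+1}/b_n\to1$ and $\sum b_na_n\lambda^{-n}=\infty$. For $s>\lambda$ put
\[P(s)=\sum_{n\ge0}b_na_ns^{-n},\qquad
\nu_s=\frac1{P(s)}\sum_{n\ge0}b_ns^{-n}\alpha_n.\]
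By Lemma~\ref{lem:harnack}, the $\nu_s$ are uniformly bounded on the geodesics
meeting any compact subset of $\Omega$, as $s\downarrow\lambda$. Let $\mu^+$
be a weak limit. Since $i(\nu_s,\alpha)=1$, a definite mass stays on the
geodesics meeting two fixed compact segments. So $\mu^+\ne0$. Since
$P(s)\to\infty$ and $b_{n+1}/b_n\to1$, shifting the index gives
$F\mu^+=\lambda\mu^+$.

Let $\nu$ be any current with $F\nu=\lambda\nu$. Then
\[i(\nu,g^n\alpha)=\lambda^{-n}\,i(\nu,\alpha)\longrightarrow0.\]
Suppose that a leaf of $\mu^+$ crosses a leaf of $\nu$. Choose neighborhoods
$B$ and $B'$ of these leaves whose members cross one another in a small disk
that embeds in $U$. Since $\mu^+(B)>0$ and $P(s)\to\infty$, the set $\alpha_n$
meets $B$ for infinitely many $n\ge0$. For these $n$ we have
$i(\nu,g^n\alpha)\ge\nu(B')>0$, a contradiction. Taking $\nu=\mu^+$ shows that
$\mu^+$ is a measured lamination. The same construction with $\alpha_{-n}$
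gives $\mu^-$.

It remains to show that $\mu^\pm$ bind. By Lemma~\ref{lem:box}, $\mu^\pm$ has
leaves in $B^\pm$. All these leaves lie in one component $\M$ of the family of
leaves of $\mu^+$ and $\mu^-$. This component is $G$-invariant, because
$F_jB^+\subset B^+$. So the closure of its set of endpoints contains the limit
set of $H_0$, and the crossing geodesics $\eta^\pm$ lie in $\Omega_\M$.

Every member of $\N$ therefore lies in the open hull of a translate of $\M$
under $\langle H,F\rangle$. By Lemma~\ref{lem:hull}, crossing members lie in
the same hull. Hence $\Omega\subset\Omega_\M$, and Lemma~\ref{lem:hull} shows
that $\mu^\pm$ bind.
\end{proof}

\section{Flat structures}\label{sec:flat}

In this section $\mu^\pm$ is any binding pair on $U=\Omega/H$. The measures
may have atoms. We replace an atom of mass $w$ by an interval of length $w$ of
parallel copies of the leaf, ordered from one side to the other. Any finite
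collection of segments of leaves can still be drawn in $U$, by pushing the
copies slightly apart.

A leaf is \emph{generic} if it is a limit of other leaves from both sides.
Generic leaves have full measure, so they are dense, and any two are joined by
a chain of crossing generic leaves. Suppose that two generic leaves of $\mu^+$
both cross two generic leaves of $\mu^-$. The pairs of leaves between them
form a Euclidean \emph{rectangle}, whose height is measured by $\mu^+$ and
whose width is measured by $\mu^-$. Thus the leaves of $\mu^+$ are horizontal.

\begin{prop}\label{prop:flat}
There is a half-translation structure $X$ on $U$ whose universal cover
$\tilde X$ is covered, away from the cone points, by the interiors of these
rectangles. The orientation-preserving circle homeomorphisms that normalize
$H$ and scale each of $\mu^\pm$ act affinely on $\tilde X$, extending the
action of $H$.
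\end{prop}

\begin{proof}
A \emph{polygon} is a disk $D\subset\Omega$ bounded by a simple cycle of
generic segments, taken alternately from $\mu^+$ and $\mu^-$. The leaves cut
$D$ in chords. Group the chords into finitely many \emph{bands}, according to
the pair of sides that they join, and discard the bands of measure zero.

Chords of $\mu^+$ end on sides lying in $\mu^-$, and conversely. So a band of
$\mu^+$ and a band of $\mu^-$ either cross completely or are disjoint, and the
bands form a finite weighted chord diagram. This diagram is connected: each
side has a band running along it, the bands along consecutive sides cross, and
every band crosses the bands along the sides where it ends. Hence the dual
square complex, with a Euclidean rectangle for each crossing, is a disk $X_D$.
Its interior vertices correspond to regions with $2j\ge4$ sides and have angle
$j\pi$.

If $D\subset\interior D'$, then $X_D$ embeds naturally in the interior of
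$X_{D'}$. Any two polygons lie in the interior of a third: join them by
generic segments, thicken using nearby generic leaves, and fill in the holes.
So $\tilde X=\bigcup_DX_D$ is a simply connected half-translation surface. The
construction uses only the crossing and the order of leaves, together with the
measures. This gives the assertion about affine maps. The group $H$ acts
freely and properly on $\tilde X$, because it does so on $\Omega$. Put
$X=\tilde X/H$.

We identify $X$ with $U$. The surface $X$ is exhausted by compact
$\pi_1$-injective subsurfaces $Y_1\subset Y_2\subset\cdots$, each tiled by
finitely many disks $X_D$. Drawing the corresponding polygons gives
orientation-preserving embeddings $e_n\colon Y_n\to U$ that induce the
inclusions $\pi_1Y_n\le H$. Homotopic embeddings of this kind are isotopic
\cite{Ep}, so we may arrange that each extends the previous ones. A compact
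$\pi_1$-injective subsurface of $U$ containing $e_n(Y_n)$ has its fundamental
group inside $\pi_1Y_{n'}$ for large $n'$. After an isotopy fixing $e_n$, it
therefore lies in $e_{n'}(Y_{n'})$. Doing this along an exhaustion of $U$
yields a homeomorphism $X\to U$ that induces the identity of $H$.
\end{proof}

We also need an upper bound on intersection numbers.

\begin{lemma}\label{lem:upper}
Let $A$ be an affine pseudo-Anosov map with stretch factor $t$. Let $\beta$ be
a finite collection of closed curves contained in an open set $V$. Then there
is a compact $K\subset V$ such that
\[i(A^n\beta,\beta)\le C+Ct^n\,m(K\cap A^nK)\qquad(n\ge0).\]
\end{lemma}

\begin{proof}
Choose two representatives $\beta',\beta''$ of $\beta$ in $V$, made of short
horizontal and vertical segments that avoid the cone points. We may assume
that $A^n\beta'$ is transverse to $\beta''$ for all $n$. Let $K$ be the union
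of embedded rectangular $\varepsilon$-neighborhoods of the segments.

The vertical segments of $A^n\beta'$ have bounded number and length, so they
meet $\beta''$ a bounded number of times. Now let $h\subset\beta'$ be a
horizontal segment and $v\subset\beta''$ a vertical one. The points of
$A^nh\cap v$ are the centers of disjoint
$\varepsilon\times\varepsilon t^{-n}$ rectangles contained in $K\cap A^nK$.
Comparing areas gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We have $\lambda>1$ by Lemma~\ref{lem:harnack}. Suppose that
$\lambda<\infty$. By Propositions~\ref{prop:measure} and~\ref{prop:flat}, $F$
induces an affine pseudo-Anosov map of $U$ with stretch factor $\lambda$. This
map acts on $H$ as $g$ does, so it is homotopic to $g|_U$. Conversely, if $g$
has an affine representative with stretch factor $t$, then $a_n\le Ct^n$ by
Lemma~\ref{lem:upper}. So $\lambda\le t$.
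\end{proof}

\section{Recurrence}\label{sec:rec}

Let $\mu^\pm$ be any binding pair with $F\mu^\pm=t^{\pm1}\mu^\pm$, where
$t>1$, and let $A\colon X\to X$ be the associated affine map. We refer to
\cite{Aa} for infinite ergodic theory. The first lemma is Hopf's argument, and
it does not use a horseshoe.

\begin{lemma}\label{lem:hopf}
Either $A$ is conservative and ergodic, or almost every orbit leaves every
compact set in both directions.
\end{lemma}

\begin{proof}
Up to null sets, the conservative part is the set of points whose forward
orbit has an accumulation point. It is also the set of points whose backward
orbit has one. The first set is a union of vertical leaves and the second is a
union of horizontal leaves. By Fubini's theorem in rectangles and the
connectedness of $X$, the conservative part is null or conull.

Suppose that it is conull. Let $\varphi$ and $\psi\ge0$ be compactly supported
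Lipschitz functions, with $\psi\ne0$. Their forward Birkhoff sums at two
points of a vertical segment differ by a bounded amount. The same is true of
backward sums on horizontal segments. As before, it follows that the sums of
$\psi$ diverge almost everywhere. By the ratio ergodic theorem, the ratios of
the sums of $\varphi$ and $\psi$ have equal forward and backward limits almost
everywhere. By Fubini's theorem again, this limit is almost everywhere
constant. Hence $A$ is ergodic.
\end{proof}

\begin{prop}\label{prop:series}
Suppose that $U$ is spanned by a horseshoe, and put
$T_N=\sum_{n=0}^Nt^{-n}a_n$. Then $A$ is conservative if and only if
$T_N\to\infty$. The area of $X$ is finite if and only if $\limsup T_N/N>0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:box}, the leaves in $B^+$ and $B^-$ define an open rectangle
$R_0\subset\tilde X$. Each $F_jR_0$ crosses $R_0$, so $GR_0$ is connected. Its
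projection to $X$ therefore contains loops representing every element of
$H_0$. Apply Lemma~\ref{lem:upper} to loops representing multiples of the
components of $\alpha$. We obtain a compact rectangle $R\subset R_0$, with
projection $Q\subset X$, and an integer $q$ such that
\begin{equation}\label{eq:lower}
t^{-n}a_n\le Ct^{-n}+C\sum_{|j|\le q}m(Q\cap A^{-n-j}Q).
\end{equation}
In particular $t^{-n}a_n$ is bounded, so a fixed shift of the index changes
$T_N$ by a bounded amount.

Let $r_n$ be the number of $\Phi\in HF^n$ with $\Phi R\cap R\ne\emptyset$.

\emph{Claim.} For large $n$ we have $r_n\le Ca_{n+2k}$.

The four boxes $F_iF_jB^+$ have positive $\mu^+$-measure. They are linearly
ordered, because their intervals are disjoint and leaves do not cross. For a
middle one, the geodesic $\eta=F_iF_j\eta^+$ lies between two horizontal
leaves of $R_0$. Choose a compact rectangle $R'\subset R_0$ that contains $R$
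in its interior and has $\eta$ between its horizontal sides.

Suppose that $n$ is large and $\Phi R$ meets $R$. Then the long thin rectangle
$\Phi R'$ crosses $R'$ horizontally, so $\Phi\eta\in\alpha_{n+2k}\cap B^+$.
This set has at most $Ca_{n+2k}$ elements. If $\Phi\eta=\Phi'\eta$, then
$\Phi R'$ meets $\Phi'R'$. Since $H$ acts properly, $\Phi^{-1}\Phi'$ then lies
in a fixed finite set. This proves the claim.

For $\Phi\in HF^n$, the area of $R\cap\Phi^{-1}R$ is at most $Ct^{-n}$. Put
$Q_n=Q\cap A^{-n}Q$. Then
\[m(Q_n)\le Cr_nt^{-n},\qquad m(Q_n\cap Q_{n+p})\le Cr_nr_p\,t^{-n-p}.\]
Together with \eqref{eq:lower} and the claim, this gives
\[C^{-1}T_N-C\le\sum_{n\le N}m(Q_n)\le CT_N+C,\qquad
\sum_{n,n'\le N}m(Q_n\cap Q_{n'})\le C(T_N+1)^2.\]

If $T_N$ is bounded, almost every point of $Q$ returns only finitely often, so
$A$ is not conservative. Suppose that $T_N\to\infty$. Then the second moment
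of the number of returns is at most a constant times the square of the first
moment. By the Kochen--Stone lemma \cite{KS}, a set of positive measure
returns infinitely often. So $A$ is conservative by Lemma~\ref{lem:hopf}.

Finally, by the mean ergodic theorem and Lemma~\ref{lem:hopf}, the averages
$\frac1N\sum_{n\le N}m(Q_n)$ tend to $m(Q)^2/m(X)$ if the area is finite, and
to $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Everything except uniqueness follows from Lemma~\ref{lem:hopf} and
Proposition~\ref{prop:series}. Suppose that $\Sigma_N\to\infty$, and let $\nu$
be a measured lamination with $F\nu=\lambda\nu$. By
Proposition~\ref{prop:measure}, $\nu+\mu^+$ is a measured lamination, and it
binds with $\mu^-$. The affine map of this new pair is ergodic, by the same
two results.

The density of $\nu$ with respect to $\nu+\mu^+$ is invariant under
$\langle H,F\rangle$. It defines an invariant function on the flat surface,
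which is therefore almost everywhere constant. Every leaf of $\nu+\mu^+$ is
crossed by a set of positive $\mu^-$-measure, so the density itself is
constant. Thus $\nu$ is a multiple of $\mu^+$. The case of $\mu^-$ is
symmetric.
\end{proof}

\section{Characterization of recurrent pseudo-Anosov maps}

We now start from the laminations and recover a horseshoe.

\begin{prop}\label{prop:converse}
Let $\mu^\pm$ bind $S$, with $f\mu^\pm=t^{\pm1}\mu^\pm$ and $t>1$. If the
affine map $A$ is conservative, then $f$ has a horseshoe spanning $S$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:hopf}, $A$ is ergodic.

\emph{Step 1. Distinct parallel generic leaves of a rectangle have no common
endpoint.} By symmetry, we only consider horizontal leaves. Let $\hat X$ be
the space of regular points of $\tilde X$ equipped with a horizontal
direction. It has at most two components. Let $O\subset\hat X$ be the open set
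of points near which all generic horizontal leaves have the same endpoint in
the given direction. In each rectangle, $O$ is a union of full horizontal
segments.

Consider the distance to the complement of $O$, measured along vertical
leaves. This function is $\Gamma$-invariant, and $A$ divides it by $t$. By
recurrence, it is $0$ or $\infty$ almost everywhere. So no rectangle meets
both $O$ and its complement, and $O$ is a union of components of $\hat X$. The
common endpoint is locally constant on $O$. If $O$ were nonempty, $\Gamma$
would preserve a set of one or two points of the circle. Hence $O$ is empty.
This proves Step 1, since an endpoint shared by two leaves is shared by all
leaves between them.

\emph{Step 2. There is a horseshoe.} Fix a rectangle $R$ with horizontal sides
$u_1,u_2$ and vertical sides $s_1,s_2$. Let $J_i^-$ be the two arcs between
$s_1$ and $s_2$. Let $J_i^+$ be small closed neighborhoods of the two arcs
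between $u_1$ and $u_2$. We number them so that $I_i^+$ is the arc cut off by
$s_i$.

Let $v_1,w_1,w_2,v_2$ be distinct generic horizontal leaves of $R$, in this
order. Let $R'$ be a compact rectangle in the interior of $R$, strictly
between $w_1$ and $w_2$. By recurrence, there are $\Phi\in\Gamma_f$ of
arbitrarily large degree $n$ with $\Phi R'\cap R'\ne\emptyset$. Then $\Phi R$
crosses $R$ horizontally between $w_1$ and $w_2$, and it extends beyond $R$ by
at least $t^n/C$ on each side.

Suppose that $\Phi s_i$ crosses $v_j$. Then all vertical leaves of $\Phi R$
between $R$ and $\Phi s_i$ cross both $v_j$ and $w_j$. By Step 1, the
geodesics crossing both of these form a relatively compact set, which has
finite $\mu^-$-measure. This is impossible for large $n$. Hence $\Phi$ sends
the two intervals $\overline{I_i^+}$ into the two closed arcs between $v_1$
and $v_2$, one into each.

Repeat the construction in a disjoint horizontal strip of $R$ to get $\Psi$.
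By Step 1, the image arcs of $\Phi$ and $\Psi$ are disjoint. So $\Phi^2\Psi^2$
and $\Psi^2\Phi^2$ form a horseshoe.

\emph{Step 3. The horseshoe spans $S$.} The axis $\eta^-$ lies between $s_1$
and $s_2$. After replacing $\eta^+$ by $F_1\eta^+$, the axis $\eta^+$ lies
between $u_1$ and $u_2$. Let $R_1$ be any rectangle. By ergodicity and
recurrence, there are $\Phi,\Psi\in\Gamma_f$ such that $\Phi R$ crosses $R_1$
horizontally and $\Psi R$ crosses it vertically. They can be chosen to pass
through any given open subset of $R_1$.

For any such pair, $\Phi\eta^+$ crosses $\Psi\eta^-$. So all these geodesics
lie in one component $\N(R_1)$ of $\Gamma_f\{\eta^+,\eta^-\}$. This component
does not change when we shrink $R_1$. Since $\tilde X$ is connected, it does
not depend on $R_1$, and so it is $\Gamma_f$-invariant. It equals $\N(R)=\N$.
Hence $\Omega=\HH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
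Theorems~\ref{B} and~\ref{C} show that (2) implies (1). Assume (1). The area
is finite, so $A$ is conservative, and Proposition~\ref{prop:converse} gives a
horseshoe spanning $S$. We have $\lambda\le t$ by Theorem~\ref{B}. By
Proposition~\ref{prop:series}, $\limsup T_N/N>0$. This forces $t=\lambda$ and
proves (2).

Uniqueness now follows from Theorem~\ref{C}. A mapping class commuting with
$f$ must then scale each of $\mu^\pm$, and Proposition~\ref{prop:flat}
realizes the centralizer by affine maps.
\end{proof}

\section{Proof of the classification theorem}

\begin{proof}[Proof of Theorem~\ref{A}]
Every geodesic crosses some curve. By the compactness argument of
Lemma~\ref{lem:harnack}, intersection numbers with a given closed geodesic are
therefore bounded by a multiple of those with finitely many curves. So finite
growth implies $\lambda<\infty$ for every horseshoe. The first assertion now
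follows from Proposition~\ref{prop:tri} and Theorem~\ref{B}.

A tempered class has no robust limits. It has no horseshoe either, since
$\lambda>1$. Now suppose that $f$ is irreducible and has a horseshoe. We must
show that $U=S$ and that $f$ is not twisting.

As $\lambda>1$, the subsurface $U$ is not a pair of pants, so it contains a
nonperipheral curve. If $\Omega\ne\HH$, a boundary geodesic of $\Omega$
projects to a simple geodesic. By Lemma~\ref{lem:hull}, this geodesic crosses
no iterate of that curve, contrary to irreducibility. Hence $U=S$.

Let $a$ be a robust forward limit of a curve $\delta$. Powers of $F_1^{-1}$
inject the lifts of $f^n\delta$ lying in $E^-$ into the lifts of $f^j\delta$
lying in $E^-$, for some $0\le j<k$. Their number is thus bounded for $n\ge0$,
and so $\Gamma_fa$ misses the open set $E^-$. Since $a$ crosses a member of
$\N$, Lemma~\ref{lem:coorient} shows that $\Gamma_fa$ meets $B^+$. In the same
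way, the orbit of every robust backward limit meets $B^-$. The two orbits
cross, so no invariant lamination contains both, and $f$ is not twisting.
\end{proof}

\end{document}
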